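\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\HH}{\mathcal H}
\newcommand{\G}{\mathcal G}
\newcommand{\NN}{\mathcal N}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\nn}{\mathbf n}
\newcommand{\vt}{\vartheta}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\curl}{curl}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Alexandrov theorem]
{Alexandrov theorem in Heisenberg groups\\ of high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C17, 53C42, 49Q20}
\keywords{Alexandrov theorem, Heisenberg group, Pansu sphere,
Heintze--Karcher inequality.}

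\begin{document}

\begin{abstract}
We prove that, for all sufficiently large $n$, Pansu spheres are the only
closed, connected, embedded $C^2$ hypersurfaces with constant horizontal mean
curvature in the Heisenberg group $\Hn$. No symmetry, convexity or stability is
assumed. The proof rests on a sharp inequality of Heintze--Karcher type.
\end{abstract}

\maketitle

\section{Introduction}

A regular set that is critical for perimeter under a volume constraint is
bounded by a hypersurface of constant mean curvature. One can therefore ask
for more than the solution of the isoperimetric problem, namely for the
classification of all closed embedded hypersurfaces of constant mean curvature.

In Euclidean space these hypersurfaces are round spheres. Alexandrov \cite{A}
proved this by reflections. A second proof, due to Reilly \cite{Re} and Ros
\cite{Ro}, compares Minkowski's formula with the Heintze--Karcher inequality
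\cite{HK}, which bounds the enclosed volume by the integral of the inverse mean
curvature. In this paper we consider the same question in the Heisenberg
group, where there are no isometric reflections across hypersurfaces.

\medskip

Let $N=2n$ and let $J$ be the standard complex structure of $\R^N$. The
Heisenberg group $\Hn$ is $\R^N\times\R$ with the product
$(z,t)\cdot(z',t')=(z+z',t+t'+\langle Jz,z'\rangle)$ and the dilations
$\Lambda_r(z,t)=(rz,r^2t)$. Its homogeneous dimension is $Q=N+2$. The
left-invariant vector fields
\[
 X_i=\frac{\partial}{\partial z_i}+(Jz)_i\frac{\partial}{\partial t},
 \quad i=1,\dots,N,\qquad X_{N+1}=T=\frac{\partial}{\partial t}
\]
are declared orthonormal. We identify a vector field $V$ with its components
$(V_H,V_T)\in\R^N\times\R$ in this frame.

By a \emph{$C^2$ domain} we mean a nonempty bounded open set
$\Omega\subset\Hn$, possibly disconnected, with boundary $\Sigma$ of class
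$C^2$. Let $|\Omega|$ be its Lebesgue measure, $\nn$ the outer unit normal, and
$\sigma$ the Riemannian area on $\Sigma$. The horizontal perimeter $P(\Omega)$
is the total mass of $dP=|\nn_H|\,d\sigma$. Away from the characteristic set
$\Sigma_0=\{\nn_H=0\}$ we define
\[
 \nu=\frac{\nn_H}{|\nn_H|},\qquad \alpha=\frac{\nn_T}{|\nn_H|},\qquad
 H=\dv\nu .
\]
The function $H$ is the horizontal mean curvature. The unit \emph{Pansu ball}
is
\begin{equation}\label{pansu}
 \Big\{(z,t):\ |z|<1,\ |t|<\tfrac12\big(\arccos|z|+|z|\sqrt{1-|z|^2}\big)\Big\}.
\end{equation}
It is a $C^2$ domain with $H=2n$. The left translates of its image under
$\Lambda_r$ are the Pansu balls of radius $r$, and their boundaries are the
\emph{Pansu spheres}.

Pansu \cite{P} conjectured that these balls are isoperimetric. Under a
symmetry assumption this was proved by Monti \cite{M}. Franceschi and Monti
\cite{FM} treated the symmetric problem in $H$-type groups and Grushin spaces,
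and pointed out that the difficulty lies in removing that assumption. In recent
preprints, Chen, Kao and Lien prove Pansu's conjecture \cite{CKL2,CKL3} and
show that Pansu spheres are the only \emph{stable} critical $C^2$ boundaries
for $n\geq2$ \cite{CKL1}.

Less is known about general critical sets. In $\mathbb H^1$, the Alexandrov
theorem is due to Ritor\'e and Rosales \cite{RR2}. Their proof uses the fact
that surfaces of constant mean curvature are ruled by geodesics, which is
special to $n=1$. For $n\ge2$ the theorem is known for rotationally invariant
hypersurfaces \cite{RR1} and for umbilic ones \cite{CCHY,CLL}. To our
knowledge, the general case was open for every $n\geq 2$. We settle it in all
but finitely many dimensions.

\begin{thm}\label{T1}
There exists an integer $n_0$ such that, for $n\geq n_0$, any compact connected
embedded $C^2$ hypersurface without boundary in $\Hn$ having constant
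horizontal mean curvature away from its characteristic set is a Pansu sphere.
\end{thm}

\noindent
The value of $n_0$ produced by the proof is very large, and we do not compute
it. The dimensions $2\leq n<n_0$ remain open.

When $H$ is constant, Minkowski's formula $(Q-1)P(\Omega)=QH|\Omega|$ holds,
see Proposition \ref{char}. In particular $H>0$, and Theorem \ref{T1} follows
from the equality case of the next result.

\begin{thm}\label{T2}
Let $n\geq n_0$ and let $\Omega\subset\Hn$ be a $C^2$ domain with
$H\geq H_0>0$ on $\Sigma\setminus\Sigma_0$, where $H_0$ is a constant. Then
\begin{equation}\label{PV}
 (Q-1)P(\Omega)\geq QH_0|\Omega|.
\end{equation}
Equality holds if and only if $\Omega$ is a finite union of Pansu balls of
radius $2n/H_0$ with disjoint closures.
\end{thm}

The literal analogue of the Heintze--Karcher inequality does not seem to be the
right tool here. In $\mathbb H^1$, Fogagnolo, Pinamonti and Verzellesi
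\cite{FPV} showed that the Pansu ball does not minimize
$|\Omega|^{-1}\int H^{-1}dP$. Our integrand depends on $\alpha$ as well as on
$H$, and it is adapted to one fixed radius. It involves the function
\[
 f(\alpha)=1+\alpha\arctan\alpha,
\]
which is the normal speed of the unit Pansu sphere under dilations. This is the
test function used for the second variation in \cite{CKL1}.

\begin{thm}\label{T3}
Let $n\geq n_0$. There is a continuous function
$\Phi:[n,\infty)\times\R\to\R$ with
\[
 \Phi(2n,\alpha)=Q-1,\qquad \partial_H\Phi(2n,\alpha)=-f(\alpha),
\]
and $\Phi(H,\alpha)<Q-1$ for $H>2n$, such that every $C^2$ domain with $H\geq n$ on
$\Sigma\setminus\Sigma_0$ satisfies
\begin{equation}\label{HKI}
 2nQ\,|\Omega|\leq\int_\Sigma\Phi(H,\alpha)\,dP .
\end{equation}
\end{thm}

\noindent
The function $\Phi$ is defined in \eqref{Phi}. As in \cite{Re,Ro} and in the
anisotropic version \cite{DMMN}, we integrate a divergence identity for the
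solution of a Dirichlet problem in $\Omega$. The main obstacle is that the
principal curvatures of the unit Pansu sphere are $1,\dots,1,2$. Its second
fundamental form thus does not have least norm among the forms with the same
trace, and the identity contains a linear term with no sign. This term can be
removed by an integration by parts on a closed hypersurface. We therefore
design the Dirichlet problem so that the weight in front of it is constant on
each level set of the solution. The equation we obtain is a relative of the
level set flows by powers of the mean curvature in \cite{Sc}. The use of
intrinsic identities on level sets has a Riemannian precedent in \cite{St}.

In Section \ref{S2}, we collect the divergence identities. In Section
\ref{S3}, we construct a vector field and prove a pointwise lower bound for its
divergence. This is the step that needs a high dimension. In Section \ref{S4},
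we solve the Dirichlet problem and prove Theorem \ref{T3}. Finally, in Section
\ref{S5} we discuss the equality case. Its last two steps, a sum of squares and
the reconstruction of the center, are variants of arguments in \cite{CKL1}.

\section{Divergence and variation formulas}\label{S2}

From now on $n\geq4$ and $N'=N-2$. We write $D_VW$ for the derivative of the
components of $W$ along $V$, $D_i=D_{X_i}$, $Du=(X_1u,\dots,X_{N+1}u)$, and
$D^2u=(X_iX_ju)$. The divergence $\dv V=\sum_iX_iV_i$ is the one associated
with Lebesgue measure. With the convention $Je_{N+1}=0$, we have
\begin{equation}\label{comm}
 [X_i,X_j]=2\langle Je_i,e_j\rangle T .
\end{equation}

\subsection{Identities on level sets}
Let $u$ be smooth, $p=Du$ and $g=|p_H|$. Where $g>0$ we let
\[
 \nu=p_H/g,\qquad\alpha=p_T/g,\qquad Z=J\nu,\qquad S=T-\alpha\nu .
\]
Let $\HH=\nu^\perp\subset\R^N$ and $\HH'=\HH\cap Z^\perp$. The tangent space of
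a level set $\Sigma$ is $\HH\oplus\R S$. We denote by $\nabla\phi$ the
projection of $D\phi$ onto $\HH$, and by $e'$ the projection of a vector $e$
onto $\HH'$. By \eqref{comm}, there is a symmetric endomorphism $A$ of $\HH$
such that
\begin{equation}\label{struct}
\begin{gathered}
 D_e\nu=Ae+\alpha Je'\quad(e\in\HH),\qquad D_\nu\nu=\nabla\log g+2\alpha Z,\\
 D_S\nu=\nabla\alpha-2\alpha^2Z,\qquad \nu\alpha=S\log g,\\
 \dv(gZ)=-N\alpha g,\qquad \dv(gS)=-\alpha Hg .
\end{gathered}
\end{equation}
We write $AZ=aZ+b$ with $b\in\HH'$, and $(Ae)'=\kappa e+A_0e$ for $e\in\HH'$,
with $\tr A_0=0$. Then
\[
 H=N'\kappa+a,\qquad |A|^2=N'\kappa^2+a^2+2|b|^2+|A_0|^2 .
\]
We also let
\[
 q=|A|^2-4Z\alpha+(N+2)\alpha^2 .
\]

If $V$ is tangent to the level sets, the coarea formula shows that
$\dv_\Sigma V=g^{-1}\dv(gV)$ is the divergence of $V$ on $\Sigma$ with respect
to $dP$. For a $1$-form $\omega$ on $\Sigma$, let $\omega'\in\HH'$ be the vector
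dual to $\omega|_{\HH'}$, and let $\curl\omega=-\frac12\sum_e d\omega(e,Je)$,
the sum being over an orthonormal basis of $\HH'$. Thus
$\curl(\psi\,d\phi)=\langle\nabla\psi,J(\nabla\phi)'\rangle$.

\begin{prop}\label{null}
Let $\phi_1,\phi_2,\phi_3$ be functions and $\omega$ a $1$-form on a smooth
noncharacteristic hypersurface, and let $\varpi=\omega+d\phi_2$. The function
\begin{equation}\label{N}
\begin{split}
 \NN={}&Z\phi_1-N\alpha\phi_1-\alpha H\phi_2-\omega(S)+\kappa\varpi(Z)
 +\phi_3\big(Z\alpha-\alpha^2-\kappa(a-\kappa)\big)\\
 &+\frac1{N'}\Big(\curl\omega-\varpi(b)+\phi_3\big(|b|^2-\tr(JA_0)^2\big)
 -\langle\nabla\phi_3,Jb\rangle\Big)
\end{split}
\end{equation}
equals $\dv_\Sigma\big(\phi_1Z+\phi_2S+(J\varpi'-\phi_3Jb)/N'\big)$.
\end{prop}

\proof
The divergences of $\phi_1Z$ and $\phi_2S$ are given by \eqref{struct}. We
claim that every $1$-form satisfies
\begin{equation}\label{L}
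 \dv_\Sigma(J\omega')=N'\big(\kappa\,\omega(Z)-\omega(S)\big)-\omega(b)
 +\curl\omega .
\end{equation}
By the Leibniz rule it is enough to consider $\omega=d\phi$. Both sides depend
only on $\Sigma$, so by the method of characteristics we may assume locally
that $g\equiv1$ and $\nu\phi\equiv0$. Then
$J(\nabla\phi)'=JD\phi+(Z\phi)\nu$. We have $\dv(JD\phi)=-NT\phi$ and
$\dv((Z\phi)\nu)=HZ\phi+[\nu,Z]\phi$, where $[\nu,Z]=-2\alpha\nu-AZ+2T$ by
\eqref{comm} and \eqref{struct}. Since $T\phi=S\phi$, this proves \eqref{L}.

By \eqref{struct}, the form $\omega_0=\sum_iZ_i\,d\nu_i$ satisfies
$\omega_0'=b$, $\omega_0(Z)=a$, $\omega_0(S)=Z\alpha-2\alpha^2$, and
\[
 \curl\omega_0=\sum_e\langle JD_{Je}\nu,D_e\nu\rangle
 =\tr(JA_0)^2-N'(\kappa^2+\alpha^2).
\]
We conclude by applying \eqref{L} to $\varpi-\phi_3\omega_0$.
\endproof

\subsection{A formula of Reilly type}
By \eqref{comm}, any two vector fields satisfy
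\begin{equation}\label{sigma2}
 \dv(D_YV-Y\dv V)+\dv Y\dv V=\sum_{i,j}X_iY_j\,X_jV_i+2\langle JD_TV,Y\rangle .
\end{equation}
For $\delta\geq0$ we let $w=\sqrt{g^2+\delta^2}$ and $\nu_\delta=p_H/w$.

\begin{prop}\label{reilly}
Let $Y=(p_H,Y_T)$, with $Y_T$ any function, and let
\[
 \G=g^{-2}\big(|\nabla g|^2+\langle\nabla Y_T,\nabla p_T\rangle\big).
\]
Where $g>0$ we have
\[
 \dv\big(D_Y\nu_\delta-Y\dv\nu_\delta-2p_TJ\nu_\delta\big)
 =\mathcal R_\delta-\dv Y\dv\nu_\delta,
\]
with
\begin{equation}\label{Rd}
 \mathcal R_\delta=\frac{g^2}{w}\Big(q+\G-\frac{4\delta^2}{w^2}\,
 \alpha(\alpha+Z\log g)\Big)+\frac{\delta^2}{w^3}\langle D_\nu Y,D_\nu p\rangle .
\end{equation}
\end{prop}

\proof
Let $a_{ij}=\delta_{ij}/w-p_ip_j/w^3$ for $i,j\leq N$. By \eqref{comm}, the
right-hand side of \eqref{sigma2} for $V=\nu_\delta$ is
\[
 \sum a_{ij}\langle D_iY,D_jp\rangle
 +2p_T\sum a_{ij}\langle JD_ip,e_j\rangle-\frac{2g}{w}Zp_T .
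\]
By \eqref{struct}, we have
\begin{align*}
 \sum a_{ij}\langle D_iY,D_jp\rangle&=\frac{g^2}{w}\big(|A|^2+N'\alpha^2+\G\big)
 +\frac{\delta^2}{w^3}\langle D_\nu Y,D_\nu p\rangle,\\
 \sum a_{ij}\langle JD_ip,e_j\rangle&=-\frac{Np_T}{w}+\frac{g^2}{w^3}(Zg+2p_T),\\
 \dv(p_TJ\nu_\delta)&=\frac gwZp_T-\frac{Np_T^2}{w}-\frac{g^2}{w^3}p_TZg .
\end{align*}
The claim follows, because $Zp_T=g(Z\alpha+\alpha Z\log g)$.
\endproof

\begin{rem}[Variation of $H$]
Take $\delta=0$ and $Y_T=0$. The field in Proposition \ref{reilly} is then
$\nabla g-gH\nu$, and for $F=1/g$ we obtain
$-F\,\nu H=\dv_\Sigma\nabla F+qF$. The level sets move with velocity $F\nu$. By
linearity, the derivative of $H$ along the flow of any vector field $V$ is
\begin{equation}\label{jacobi}
 \dot H=-\dv_\Sigma\nabla F-qF+(V-F\nu)H,\qquad
 F=\langle V,\nn\rangle/|\nn_H| .
\end{equation}
Here the last term is a derivative of $H$ along a tangent field.
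\end{rem}

\subsection{Characteristic points and boundary terms}

\begin{prop}\label{char}
Let $\Omega$ be a $C^2$ domain. The set $\Sigma_0$ is locally contained in a
$C^1$ submanifold of $\Sigma$ of codimension $n$, and
\begin{equation}\label{int3}
 \int_\Sigma|\nn_H|^{-3}d\sigma<\infty .
\end{equation}
If $H$ is constant on $\Sigma\setminus\Sigma_0$, then
$(Q-1)P(\Omega)=QH|\Omega|$.
\end{prop}

\proof
Let $\phi$ be a $C^2$ defining function. At a characteristic point the tangent
space is $\R^N$, and by \eqref{comm} the matrix $(X_iX_j\phi)_{i,j\leq N}$ has
an invertible skew part. Its rank is thus at least $n$. Hence $n$ of the
functions $X_j\phi$, $j\le N$, belong to a system of $C^1$ coordinates on
$\Sigma$. This gives the first two claims.

The first variation of $P$ along a field $V$ is a linear functional bounded by
$C\|V\|_{W^{1,1}(\Sigma)}$. It equals $\int H\langle V,\nn\rangle d\sigma$ when
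$V$ vanishes near $\Sigma_0$. By \eqref{int3}, such fields are dense in
$W^{1,1}(\Sigma)$. If $H$ is constant, the formula therefore holds for all $V$,
and we apply it to the generator of dilations.
\endproof

We call a map $Y(u,p)=(p_H,Y_T(u,p))$ \emph{admissible} if it is $C^1$ for
$p\neq0$, satisfies $Y(u,\mu p)=\mu Y(u,p)$ for all $\mu\in\R$, and
\[
 |\partial_pY|\leq C,\qquad |\partial_uY|\leq C|p|,\qquad
 \langle\partial_pY\,e,e\rangle\geq C^{-1}|e|^2\quad(e\in\R^{N+1}).
\]
If $u\in W^{2,2}$, then $Dp_H=0$ a.e.~on $\{g=0\}$. So \eqref{comm} gives
\begin{equation}\label{zero}
 Du=0\quad\text{and}\quad D^2u=0\quad\text{a.e.~on }\{g=0\}.
\end{equation}
We let $\mathcal R_\delta=0$ on this set.

\begin{prop}\label{bdry}
Let $\Omega$ be a $C^2$ domain and let
$u\in W^{2,2}(\Omega)\cap C^1(\overline\Omega)$ vanish on $\Sigma$, so that
$Du=\mu\nn$ there. Let $Y=Y(u,Du)$ be given by an admissible map.
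\begin{itemize}
\item[i)] For $\delta>0$, with an error that is uniform in $u$,
\[
 \int_\Omega(\mathcal R_\delta-\dv Y\dv\nu_\delta)
 =-\int_\Sigma|\mu|\langle Y(0,\nn),\nn\rangle H\,d\sigma+O(\delta).
\]
\item[ii)] If $u$ ranges in a precompact subset of $C(\overline\Omega)$, then
$\|u\|_{W^{2,2}}\leq C(1+\|\dv Y\|_{L^2})$.
\end{itemize}
\end{prop}

\proof
Assume first that $\Sigma$ and $u$ are smooth. The flux density of
$D_YV-Y\dv V$ is $\sum_{i,j}Y_i(\nn_jX_i-\nn_iX_j)V_j$, and it contains only
tangential derivatives of $V$. The field $J\nu_\delta$ is tangent to $\Sigma$.
Let
\begin{gather*}
 Y^0=Y(0,\nn),\qquad h=|\nn_H|^2,\qquad
 \mathcal V=hY^0-\langle Y^0,\nn\rangle\nn_H,\\
 \mathcal A=\sum_{i,j}Y^0_i(\nn_jX_i-\nn_iX_j)(\nn_H)_j,\qquad
 \mathcal P(\mu,h)=\int_0^\mu\frac{\delta^2r\,dr}{(r^2h+\delta^2)^{3/2}} .
\end{gather*}
The field $\mathcal V$ is tangent to $\Sigma$ and $|\mathcal Vh|\leq Ch$. For
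$V=\nu_\delta=(\mu/w)\nn_H$ the flux density is
\[
 \frac{\mu^2}{w}\mathcal A+\mu\,\mathcal V\Big(\frac\mu w\Big)
 =\frac{\mu^2}{w}\mathcal A-\Big(\frac{\mu^4}{2w^3}+\partial_h\mathcal P\Big)
 \mathcal Vh+\mathcal V\big(\mathcal P(\mu,h)\big).
\]
Denoting by $\dv_\sigma$ the divergence on $\Sigma$ with respect to $\sigma$,
the left-hand side in i) is thus
\begin{equation}\label{exact}
 \int_\Sigma\Big[\frac{\mu^2}{w}\mathcal A
 -\Big(\frac{\mu^4}{2w^3}+\partial_h\mathcal P\Big)\mathcal Vh
 -\mathcal P\dv_\sigma\mathcal V\Big]d\sigma .
\end{equation}
This identity involves only two derivatives of $\Sigma$ and no derivative of
$\mu$. It extends to our data by approximating $\Sigma$ in $C^2$ and $u$ in
$W^{2,2}\cap W_0^{1,4}$. Now we have
\begin{gather*}
 0\le\mathcal P\leq\frac\delta h,\qquad
 |\partial_h\mathcal P|\leq\frac{2\delta}{h^2},\\
 \Big|\frac{\mu^2}w-\frac{|\mu|}{h^{1/2}}\Big|\leq\frac\delta h,\qquad
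 \Big|\frac{\mu^4}{w^3}-\frac{|\mu|}{h^{3/2}}\Big|\leq\frac{3\delta}{h^2}.
\end{gather*}
By \eqref{int3}, the integral \eqref{exact} is
$\int|\mu|\big(h^{-1/2}\mathcal A+\mathcal V(h^{-1/2})\big)d\sigma+O(\delta)$.
The factor multiplying $|\mu|$ is the flux density of $D_{Y^0}\nu-Y^0\dv\nu$,
that is, $-\langle Y^0,\nn\rangle H$. This proves i).

For ii) we use \eqref{sigma2} with $V=Du$. The flux density is $O(\mu^2)$ plus
the derivative of $\mu^2/2$ along the tangent field
$Y^0-\langle Y^0,\nn\rangle\nn$. We integrate by parts on $\Sigma$, approximate
as above, and use the ellipticity of $Y$, to find
\[
 \|D^2u\|_{L^2}^2\leq C\big(1+\|\dv Y\|_{L^2}^2+\|Du\|_{L^4}^4
 +\|Du\|^2_{L^2(\Sigma)}\big).
\]
For any $\eps>0$, the last two terms are at most
$\eps\|D^2u\|_{L^2}^2+C_\eps$. This follows from the trace inequality and from
$\|Dv\|_{L^4}^4\leq C\|v\|_\infty^2\|D^2v\|_{L^2}^2$, applied to
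$v=u-\tilde u$. Here $\tilde u$ is uniformly close to $u$, and is taken from a
fixed finite subset of $C_c^\infty(\Omega)$.
\endproof

\section{A pointwise inequality}\label{S3}

In this section we construct a vector field depending on $u$ and its
derivatives. Its divergence is at least $N(N+2)$, up to a term of the form
\eqref{N}, when $u$ solves a suitable equation.

\subsection{The vector field}
We use the following functions of $\alpha$:
\[
 \vt=\arctan\alpha,\quad y=\frac1{1+\alpha^2},\quad f=1+\alpha\vt,\quad
 K=\frac{f^2-1}{\alpha},\quad k=ff'-K .
\]
They satisfy
\begin{equation}\label{fid}
 f-\alpha f'=y,\qquad K'-f'^2=y(1+y).
\end{equation}
The functions $f\cos\vt\in[1,\pi/2]$, $K\cos\vt=\vt(2\cos\vt+\vt\sin\vt)$ and
$k=\cos\vt(\sin\vt-\vt\cos\vt)$ are smooth for $\vt\in[-\pi/2,\pi/2]$. We let
\[
 s=gf(\alpha),\qquad \xi=\log s,\qquad m=sf,\qquad Y=(p_H,gK(\alpha)).
\]
By \eqref{fid} we have $dg^2+dY_T\,dp_T=ds^2+g^2(2+\alpha^2)d\vt^2$. It follows
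that $Y$ is admissible and that
\begin{equation}\label{G}
 \G=f^2|\nabla\xi|^2+(2+\alpha^2)|\nabla\vt|^2 .
\end{equation}

These definitions are adapted to the radius $1$. We now let the radius depend
on the level. Given a smooth function $R=R(u)>0$, constant near $\pm\infty$, we
let $\gamma=R^2R'$ and we replace the definitions above with
\begin{equation}\label{scaled}
\begin{gathered}
 \vt=\arctan(R\alpha),\qquad s=R^{-2}gf(R\alpha),\qquad m=sf(R\alpha),\\
 Y=(p_H,RgK(R\alpha)).
\end{gathered}
\end{equation}
This $Y$ is again admissible. In the model case, the level set where $R=r$ is
the Pansu sphere of radius $r$ centered at $0$, and $\gamma=s=1$.

Given a constant $\Theta$ and a function $\Xi=\Xi(\xi,\vt)$, our vector field
is
\[
 W=D_Y\nu-HY-2p_TZ+\Theta R\,\nu+NR^{-1}\Xi\,Y .
\]
At a point where $R=r$, replace $u$ with $r^{-3}u\circ\Lambda_r$ and $R(\cdot)$
with $r^{-1}R(r^3\,\cdot)$. This leaves $\vt$, $s$, $\gamma$, $g(q+\G)$ and the
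divergence of each summand of $W$ unchanged, while $g,\alpha,H,\dv Y$ become
$r^{-2}g$, $r\alpha$, $rH$, $r^{-1}\dv Y$. \emph{In pointwise computations we
may therefore assume that $R=1$ at the point, and we do so in the rest of this
section.}

Let us define
\begin{align*}
 \lambda&=\Xi+\Xi_\xi,\qquad
 \Psi=-m\Xi-(3m-sy)\Xi_\xi+m\alpha y\,\Xi_\vt,\\
 \omega&=-\Xi_\xi\big(k\,d\xi+(1+y)d\vt\big)+\Xi_\vt\big(f^2y\,d\xi-k\,d\vt\big).
\end{align*}

\begin{prop}\label{divW}
Where $g>0$ we have
\begin{equation}\label{divXi}
 \dv(R^{-1}\Xi Y)=\lambda\dv Y-gH\Xi_\xi+g\,\omega(S)+\gamma g\Psi .
\end{equation}
\end{prop}

\proof
We have $Y=R^2m\nu+RgKS$. By \eqref{struct},
$\nu(R\alpha)=S\xi-(f'/f)S\alpha+\gamma g\alpha$. Using also \eqref{fid} and
$m-g\alpha K=g$, we find
\begin{align*}
 \dv Y&=Y\xi+gH+g\big(k\,S\xi+(1+y)S\vt\big)+\gamma g(3m-sy),\\
 Y\vt&=g\big(f^2y\,S\xi-k\,S\vt\big)+\gamma gm\alpha y .
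\end{align*}
We insert these formulas into
$\dv(R^{-1}\Xi Y)=\Xi\dv Y+\Xi_\xi Y\xi+\Xi_\vt Y\vt-\gamma gm\Xi$.
\endproof

Let $\NN$ be the function \eqref{N} associated with the form $N\omega$ and with
functions $\phi_1,\phi_2,\phi_3$ of $(\xi,\vt)$. Propositions \ref{reilly} and
\ref{divW} give
\begin{equation}\label{master}
 \dv W+g\NN-N(N+2)=I-\eta\dv Y,\qquad \eta=H-N\lambda,
\end{equation}
where
\[
 I=g\big(q+\G+N\omega(S)+\NN+\gamma(\Theta+N\Psi)\big)
 +H(\Theta-Ng\Xi_\xi)-N(N+2).
\]
The derivatives along $S$ cancel in $I$. Thus $I$ is a quadratic polynomial in
$A,\nabla\xi,\nabla\vt$, with coefficients depending on $\xi,\vt,\gamma$.

\subsection{Choice of the coefficients}
We fix a smooth function $\chi=\chi(\xi)$ with values in $[0,1]$, such that
$\chi=1$ on $[-1,1]$, $\chi=0$ for $|\xi|\geq4$, and $|\chi'|\leq1/2$. We also
fix a smooth convex function $\psi$ with $\psi=0$ on $(-\infty,1/2]$ and
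$\psi'=1$ on $[1,\infty)$.

Let $c>0$ be small. We choose a smooth nondecreasing function $\ell$ with
$\ell=c\psi'$ for $\xi\leq c^{-2}$, $\ell=1/2$ for $\xi\geq c^{-2}+1$, and
$\ell'\leq1$. For $\rho\in[0,1]$ we let
\begin{gather*}
 \Gamma=\exp\Big(-\int_{-\infty}^\xi\ell\Big),\qquad
 B=\frac{(s-1)^2}{(1+s)^{5/2}},\\
 m_\rho=\frac{s^2}{g+\rho(1-\chi)},\qquad
 E=E_\rho=\frac1{m_\rho+(1-s)^2/4}.
\end{gather*}
Since $g=s/f$, these are functions of $(\xi,\vt)$, and $m_0=m$. The parameter
$\rho$ only serves to make $E$ a Lipschitz function of $p$. For $M\geq1$ we
define
\begin{gather}
 \Theta=N+1-cN,\qquad \Xi=\Gamma+cE,\label{choice}\\
 \phi_1=\chi(\alpha-N\vt)-NMcB\alpha,\quad
 \phi_2=\chi\Big(N'\vt-Nc\frac Km\Big),\quad \phi_3=4-3\chi .\notag
\end{gather}

The symbol $\lesssim$ denotes an inequality up to a constant independent of
$N,M,c,\rho$. We have
\begin{equation}\label{Eest}
 |\partial_\xi^i\partial_\vt^jE|\lesssim f^j(1+s)^{-2},\qquad i+j\leq2 .
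\end{equation}
For $|\xi|\leq4$ this holds because $E$ is smooth up to $\vt=\pm\pi/2$. For
$|\xi|\geq4$ it follows from
$|\partial_\xi^i\partial_\vt^jm_\rho|\lesssim f^jm_\rho$, which holds because
$1/f$ is smooth in $\vt$. Moreover,
$\ell\Gamma+|(\ell\Gamma)'|\lesssim c$, the function $s\Gamma^2$ is
nondecreasing and eventually constant, and $(1+s)^{-1/2}\leq\Gamma\leq1$.
Hence, for small $c$,
\begin{equation}\label{lam}
 \lambda=(1-\ell)\Gamma+c(E+E_\xi)\in[\Gamma/3,2\Gamma].
\end{equation}
The function $K/m$ is smooth up to $\vt=\pm\pi/2$. So the form
$\omega_1=\omega-c\,d(\chi K/m)$ satisfies
\begin{equation}\label{omest}
\begin{gathered}
 |\omega_1(\partial_\xi)|+|\omega_1(\partial_\vt)|
 \lesssim\ell\Gamma+cf(1+s)^{-2}\lesssim cf,\\
 |d\omega_1(\partial_\xi,\partial_\vt)|\lesssim cf^2,
\end{gathered}
\end{equation}
and so does $\omega$. Finally, we let $U=g(2\lambda-N\Xi_\xi)$.

\begin{thm}\label{point}
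There exist positive constants $\xi_0,M,c,\rho_0,n_0$ with the following
property. For every $n\geq n_0$ there is $C_1>0$ such that, for all
$\rho\in[0,\rho_0]$ and $\gamma\in[0,1]$,
\[
 I\geq \eta U-C_1(\eta^2+|\eta|)-C_1(1-\gamma)\mathbf 1_{\{|\xi|\leq\xi_0\}} .
\]
\end{thm}

\subsection{Proof of Theorem \ref{point}}
The constants are chosen in this order: $\xi_0\geq4$ large, $M$ large, $c$ and
$\rho_0$ small, $N$ large. In particular $\xi_0\leq c^{-2}$.

\medskip
\emph{Step 1. Reduction to an inequality in $(\xi,\vt)$.}
We write
\[
 \kappa=\lambda+x,\qquad a=2\lambda+v,\qquad \nabla\vt=\chi Z+\beta,
\]
so that $\eta=N'x+v$. The form $\varpi$ in \eqref{N} is now
$\varpi=N'd(\chi\vt)+N\omega_1$. We expand $I$ using \eqref{G} and
\begin{align*}
 N'\kappa^2+a^2&=(N+2)\lambda^2+2\lambda(\eta+v)+N'x^2+v^2,\\
 \kappa(a-\kappa)&=\lambda^2+\lambda v+xv-x^2,\\
 \kappa\varpi(Z)&=\lambda\varpi(Z)+(\eta-v)\varpi(Z)/N',\\
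 (\phi_3-4)d\alpha+d\phi_1+\lambda\varpi&=-2\chi(2+\alpha^2)d\vt
 +L_2\,d\xi+L_3\,d\vt,
\end{align*}
where
\[
 L_2\,d\xi+L_3\,d\vt=(\alpha-2\vt)d\chi+N'(\lambda-1)d(\chi\vt)
 +N\lambda\omega_1-NMc\,d(B\alpha).
\]
The result is
\begin{equation}\label{expand}
\begin{split}
 I={}&g\big(\QQ+L_1v+L_2Z\xi+L_3\langle\beta,Z\rangle+I_0\big)\\
 &+\eta\big(U+\Theta-g\alpha\phi_2+g\varpi(Z)/N'\big),
\end{split}
\end{equation}
with $L_1=(3\chi-2)\lambda-\chi\varpi(\partial_\vt)/N'$ and
\begin{align*}
 \QQ={}&(N'+\phi_3)x^2+v^2-\phi_3xv+2|b|^2+|A_0|^2+f^2|\nabla\xi|^2
 +(2+\alpha^2)|\beta|^2\\
 &-\frac1{N'}\big\langle vZ+b,\,\varpi(\partial_\xi)\nabla\xi
 +\varpi(\partial_\vt)\beta\big\rangle\\
 &+\frac1{N'}\Big(N\curl\omega+\phi_3\big(|b|^2-\tr(JA_0)^2\big)
 -\langle\nabla\phi_3,Jb\rangle\Big),\\
 I_0={}&(N+2-\phi_3)\lambda^2+(1-\chi)(N'+\chi)\alpha^2-2\chi^2+\chi L_3\\
 &+N\chi\alpha\vt(N-N'\lambda)
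 +N^2c\Big(MB\alpha^2+\lambda\chi\frac{\alpha K}m\Big)+\gamma(\Theta+N\Psi)\\
 &+g^{-1}\Big(N^2\big(\lambda(1-c-g\Xi_\xi)-1\big)+N(\lambda-2)\Big).
\end{align*}

Let
\[
 \mathcal E=N'x^2+v^2+|b|^2+|A_0|^2+(1+\alpha^2)(|\nabla\xi|^2+|\beta|^2).
\]
By \eqref{omest}, all the terms of $\QQ$ without a sign are
$\lesssim(c+N^{-1/2})\mathcal E$ in absolute value, except for
\[
 |\langle vZ+b,\chi\beta+\vt\chi'\nabla\xi\rangle|
 \leq\tfrac12(v^2+|b|^2)+|\beta|^2+\tfrac{\pi^2}{16}|\nabla\xi|^2 .
\]
Since $f^2\geq1+\alpha^2$, we get $\QQ\geq\mathcal E/4$.

With constants depending on $N$ and $c$, the function $g\alpha\phi_2$ is
bounded and $|\varpi(Z)|\leq C(1+s)^{-1/2}(\mathcal E^{1/2}+\chi)$. As
$g\leq s$, the second line of \eqref{expand} is at least
$\eta U-C(\eta^2+|\eta|)-g\mathcal E/8$. The function $g(\Theta+N\Psi)$ is
bounded for $|\xi|\leq\xi_0$. By Young's inequality, it remains to prove that
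\begin{equation}\label{goal}
 gI_0\geq 2g\big(L_1^2+y(L_2^2+L_3^2)\big)\qquad
 \text{if }\gamma=1\text{ or }|\xi|\geq\xi_0 .
\end{equation}

\medskip
\emph{Step 2. The range $|\xi|\geq\xi_0$.}
Here $\chi=0$, and $2gL_1^2=8g\lambda^2$ is absorbed by the term $N'g\lambda^2$
of $gI_0$. Recall that $gm=s^2$. The contribution of $cE$ to $g\Psi$ is bounded,
by \eqref{Eest}. The contribution of $\Gamma$ is at least
$s^2\Gamma(2\ell-1)$, which vanishes for large $s$. Thus $g\Psi\geq-C(c)$.

Let us define
\begin{align*}
 \ZZ_1&=\lambda(1-c-g\Xi_\xi)-1+McBg\alpha^2,\\
 \ZZ_2&=g\ell^2\Gamma^4+c^2g(1+s)^{-4}+M^2c^2B^2m .
\end{align*}
We have $gI_0-2gL_1^2\geq N^2\ZZ_1-C(c)N$. By \eqref{lam} and \eqref{omest}, we
also have $gy(L_2^2+L_3^2)\lesssim N^2\ZZ_2$. So \eqref{goal} follows, for $c$
small and then $N$ large, from the two estimates
\begin{equation}\label{ZZ}
 \ZZ_1\gtrsim c,\qquad \ZZ_2\lesssim M^2c\,\ZZ_1 .
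\end{equation}

Assume that $\xi\leq-\xi_0$. Then $\Gamma=1$, $\ell=0$ and $1/2\leq B\leq1$.
Since $m_\rho\leq m$ and $s\leq m$, we have $|E-4|+|E_\xi|\lesssim m$. Hence
\[
 \ZZ_1=c\big(E+(1-g)E_\xi-1+O(c)+MBg\alpha^2\big)
 \geq c\big(2-Cm+\tfrac12Mg\alpha^2\big)
\]
with $C$ absolute. As $m=gf^2\lesssim s+g\alpha^2$, we get $\ZZ_1\geq c(1+m)$
for large $\xi_0$ and $M$. This proves \eqref{ZZ}.

Assume that $\xi\geq\xi_0$, and let $\Pi=s\ell\Gamma^2$. Here $E_\xi\leq0$, so
that
\[
 -\lambda g\Xi_\xi\geq\lambda g\ell\Gamma\geq\Pi/(3f).
\]
If $\xi\leq c^{-2}$, then $\Pi\geq c\sqrt s$ and $1-\lambda(1-c)\lesssim c\xi$.
If $\xi\geq c^{-2}$, then $\Pi\geq c\exp(c^{-2}/2)\geq12$ and
$1-\lambda(1-c)\leq1\leq c\xi$. For large $\xi_0$, in both cases
\[
 1-\lambda(1-c)\leq\min\{\Pi/12,\ c\sqrt s\},\qquad\Pi\geq c .
\]
We use the bound $\Pi/12$ when $f\leq2$. We use the bound $c\sqrt s$ when
$f\geq2$, and in this case $Bg\alpha^2\gtrsim\sqrt s$. For large $M$ we obtain
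\[
 \ZZ_1\geq\frac{\Pi}{6f}+\frac12McBg\alpha^2\gtrsim c .
\]
On the other hand,
\[
 g\ell^2\Gamma^4\lesssim\frac{c\Pi}f,\qquad
 \frac{c^2g}{(1+s)^{4}}\leq\frac{c\Pi}f,\qquad
 B^2m\lesssim\frac1f+Bg\alpha^2 .
\]
This proves \eqref{ZZ} again.

\medskip
\emph{Step 3. Cancellation at $s=1$.}
Let $\gamma=1$. Near $s=1$ we have $\chi=\Gamma=1$ and $E=1/m+O((s-1)^2)$. Thus
$\lambda_1=\lambda-1$ vanishes at $s=1$. Writing $\equiv$ for equality modulo
$O((s-1)^2)$ at fixed $\alpha$, we have
\[
 \Xi\equiv1+\frac cm,\qquad \Xi_\xi\equiv\lambda_1-\frac cm,\qquad
 y\,\Xi_\vt\equiv-\frac{cf'}{mf}.
\]
By \eqref{fid} it follows that
\begin{gather*}
 \omega_1\equiv-\lambda_1\big(k\,d\xi+(1+y)d\vt\big),\qquad
 L_3\equiv-(2+Ny)\lambda_1,\\
 \Theta+N\Psi\equiv N+1-Nsf-N(3f-y)\lambda_1 .
\end{gather*}
In particular, $L_1=L_2=L_3=0$ at $s=1$. Since $\alpha K/m=1/g-1/m$, the terms
of $I_0$ that contain $c$ explicitly cancel, and
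\begin{align*}
 I_0\equiv{}&(N+1)(1+2\lambda_1)-2-(2+Ny)\lambda_1+N(f-1)(2-N'\lambda_1)\\
 &+N+1-Nsf-N(3f-y)\lambda_1+N^2(f-1)\lambda_1+Nf\lambda_1-Nf/s\\
 ={}&Nf(2-s-1/s)\equiv0 .
\end{align*}
This holds for all values of $N,M,c,\rho$.

\medskip
\emph{Step 4. The range $|\xi|\leq\xi_0$, with $\gamma=1$.}
Here $\Gamma=e^{-c\psi}$. The functions $L_1$, $L_2/f^2$, $L_3/f^2$ and
$I_0/f^2$ are smooth in $(\xi,\vt,c,\rho)$, up to $\vt=\pm\pi/2$ and
$c=\rho=0$. The coefficients of $\omega_1$ and the function $\lambda-1$ vanish
for $c=0$. By Step 3 and compactness,
\begin{equation}\label{cost}
 g\big(L_1^2+y(L_2^2+L_3^2)\big)\lesssim(1+N^2M^2c^2)(s-1)^2m .
\end{equation}

The function $I_0$ is a polynomial of degree two in $N$. By Step 3, each of its
coefficients vanishes to second order at $s=1$. Therefore
\begin{equation}\label{gain}
 gI_0\geq N^2c\,(\ZZ+MBg\alpha^2)-C(M)N(s-1)^2m,
\end{equation}
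where
\[
 \ZZ=\frac{\lambda(1-c-g\Xi_\xi)-1+\chi(1-\lambda)g\alpha\vt}{c}
 +\lambda\chi(1-f^{-2}).
\]
The function $\ZZ/(s-1)^2$ is smooth on the same compact set, and it does not
depend on $M$ or $N$. For $\vt=c=\rho=0$ we have $g=s$ and $E=4/(1+s)^2$, and we
compute
\[
 \ZZ=\frac{(s-1)^2(3-s)}{(1+s)^3}+\big((s-1)\psi'(\xi)-\psi(\xi)\big).
\]
The second summand is nonnegative, because $\psi\leq\xi\psi'\leq(s-1)\psi'$.
For $s\geq3$ the sum is at least $s-1-\log s-(s-3)/4>0$. Thus $\ZZ/(s-1)^2$ has
a positive lower bound when $|\vt|,c,\rho$ are smaller than an absolute
constant. For the remaining values of $\vt$ we have
$Bg\alpha^2\gtrsim(s-1)^2m$. Hence, for large $M$,
\[
 \ZZ+MBg\alpha^2\gtrsim(s-1)^2m .
\]
Now \eqref{goal} follows from \eqref{cost} and \eqref{gain}, choosing $c$ small
and then $N$ large. \qed

\section{The Heintze--Karcher inequality}\label{S4}

In this section we prove Theorem \ref{T3}. We fix the constants of Theorem
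\ref{point}; the value of $n_0$ will be increased twice more.

\subsection{The integrand}
For $H\geq N/2$ we define
\begin{equation}\label{Phi}
\begin{split}
 \Phi(H,\alpha)&=\sup_{s>0}\big\{\Theta+m\big(N(\Gamma+cE_0)-H\big)\big\}\\
 &=N+1-\inf_{s>0}\big\{G(s,\alpha)+sf(\alpha)(H-N)\big\},
\end{split}
\end{equation}
where
\[
 G(s,\alpha)=\frac{Nc\,(1-s)^2}{4sf+(1-s)^2}+Nsf(1-\Gamma).
\]
The function $G$ is continuous and nonnegative for $s\geq0$, and it vanishes
only at $s=1$. Let $s_*>1$ be such that $\Gamma\leq1/2$ for $s\geq s_*$. For
such $s$ the expression in the infimum is larger than at $s=1$. So the infimum
is a minimum over $[0,s_*]$. It follows that $\Phi$ is continuous, that
$\Phi<N+1$ for $H>N$, and that
\begin{equation}\label{Phiexp}
\begin{gathered}
 |\Phi-(N+1)|\leq s_*f\,|H-N|,\\
 \Phi=N+1-f(\alpha)(H-N)+o(H-N)\quad\text{as }H\to N,
\end{gathered}
\end{equation}
locally uniformly in $\alpha$. Notice also that $\Theta\le\Phi\le Cf$ and
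$f\,dP\leq\frac\pi2d\sigma$.

\subsection{The Dirichlet problem}
Let $\Omega$ be as in Theorem \ref{T3}. We denote the mean curvature of its
boundary by $H_\Sigma$. Fix $\tau>0$ and $\rho\in(0,\rho_0]$. By \eqref{lam},
there is $r_0\in(0,1)$ such that
\begin{equation}\label{r0}
 \tau N\lambda/r_0\geq C_1\qquad\text{for }|\xi|\leq\xi_0 .
\end{equation}
We choose a smooth nondecreasing function $R>0$, constant near $\pm\infty$,
with $R(0)=1$. We require that $\gamma\leq1$ for $u\leq0$, and that $\gamma=1$
when $r_0\leq R\leq1$. In the latter range $R(u)=(1+3u)^{1/3}$.

Through \eqref{scaled}, the quantities $\Xi,\lambda,U$ of Section \ref{S3}
become functions of $(u,p)$. Since $\rho>0$, $\Xi$ is a smooth function of
$(s,s/f)$ up to $s/f=0$ and $s=0$. Therefore $\lambda$ and $U$ are continuous,
with $\lambda=1+4c$ and $U=0$ at $p=0$. The map $\Xi Y$ is locally Lipschitz,
with $|\partial_p(\Xi Y)|\leq C$ and $|\partial_u(\Xi Y)|\leq C|p|$. Moreover,
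$|U|\leq C(1+s)^{1/2}$ and $U\geq0$ for $\xi\geq4$. So, for small $\eps>0$, the
continuous function
\[
 \mathcal F(u,p)=N\lambda/R+\eps RU
\]
satisfies $0\leq\mathcal F\leq C(1+|p|)^{1/2}$. For $\delta>0$ we consider the
problem
\begin{equation}\label{PDE}
 \dv\big(\nu_\delta+\eps Y(u,Du)\big)=\mathcal F(u,Du)\ \text{ in }\Omega,
 \qquad u=0\ \text{ on }\Sigma .
\end{equation}

In Euclidean coordinates this is a uniformly elliptic equation in divergence
form. Its flux is Lipschitz in $p$, its derivatives in the other variables are
$O(1+|p|)$, and the right-hand side is sublinear. We use the following standard
facts about such equations. A weak solution $u_\delta\in W^{1,2}_0(\Omega)$
exists \cite{LL}. It is bounded in $W^{1,2}(\Omega)$ and in a H\"older space on
$\overline\Omega$, in terms of the coercivity and growth constants only
\cite[Chapter 4]{LU}. As $|\nu_\delta|\leq1$, these bounds do not depend on
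$\delta$. For fixed $\delta$ we have $u_\delta\in C^1(\overline\Omega)$
\cite[Theorem 1]{Li}, and then $u_\delta\in W^{2,2}(\Omega)$ by difference
quotients. Testing \eqref{PDE} with the positive part of $u_\delta$ shows that
$u_\delta\leq0$.

\begin{prop}\label{limit}
There exists $u\in W^{2,2}(\Omega)\cap C(\overline\Omega)$, with $u\leq0$ in
$\Omega$ and $u=0$ on $\Sigma$, such that:
\begin{itemize}
\item[i)] the function $H=\mathcal F-\eps\dv Y\in L^2(\Omega)$ equals $\tr A$
a.e.~on $\{g>0\}$;
\item[ii)] $g(|A|^2+\alpha^2+\G)$ is integrable on $\{g>0\}$;
\item[iii)] we have
\begin{align}
 \int_{\{g>0\}}g(q+\G)-\int_\Omega H\dv Y&\leq-\int_\Sigma mH_\Sigma\,dP,
 \label{I1}\\
 \int_\Omega\big((\Theta R+\tau)H+\Theta R'g\big)&\leq(\Theta+\tau)P(\Omega).
 \label{I2}
\end{align}
\end{itemize}
\end{prop}

\proof
When $R=1$, formula \eqref{G} gives
$|\nabla\log g|+|\nabla\log f|\lesssim\G^{1/2}$ and
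$|Z\alpha|\lesssim(1+|\alpha|)\G^{1/2}$. Hence, if $n_0$ is large, the
expression $\mathcal B_\delta$ in parentheses in \eqref{Rd} satisfies
\begin{equation}\label{coerc}
 \mathcal B_\delta+C\geq\tfrac12(|A|^2+\alpha^2+\G).
\end{equation}
By scaling this holds at all points, with $C$ depending on $\min R$. Since
$D_\nu Y=\partial_pY\,D_\nu p+g\,\partial_uY$, the last term in \eqref{Rd} is at
least
\begin{equation}\label{err}
 -C\,\frac{\delta^2g}{w^3}\,|Du|\,|D^2u| .
\end{equation}
On $\Sigma$ we have $|\mu|\langle Y(0,\nn),\nn\rangle d\sigma=m\,dP$. So
Proposition \ref{bdry} i) and \eqref{PDE} give, for $u=u_\delta$,
\begin{equation}\label{energy}
 \int_\Omega\big(\mathcal R_\delta+\eps(\dv Y)^2-\mathcal F\dv Y\big)
 +\int_\Sigma mH_\Sigma\,dP=O(\delta).
\end{equation}
As $H_\Sigma\geq0$, we deduce that
$\|\dv Y\|_{L^2}^2\leq C(1+\|D^2u_\delta\|_{L^2})$. By Proposition \ref{bdry}
ii), the functions $u_\delta$ are bounded in $W^{2,2}(\Omega)$.

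Along a sequence $\delta\to0$, they converge to a function $u$ uniformly and
weakly in $W^{2,2}$. The gradients converge in $L^2$ and a.e., both in $\Omega$
and on $\Sigma$. Then $\mathcal F$ converges in $L^2$, $\dv Y$ converges weakly
in $L^2$, and $\dv\nu_\delta\rightharpoonup H$. By Egorov's theorem, $\{g>0\}$
is exhausted up to a null set by sets on which $Du_\delta\to Du$ uniformly and
$|Du|+1/g$ is bounded. On these sets $\dv\nu_\delta\rightharpoonup\tr A$, and
i) follows.

The function $g^2w^{-1}(\mathcal B_\delta+C)$ is a nonnegative, hence convex,
quadratic polynomial in the second derivatives of $u_\delta$. Its coefficients
converge uniformly on the sets above. So the lower limit of its integral is at
least $\int_{\{g>0\}}g(q+\G+C)$, while $\int g^2/w\to\int g$. The factor
$\delta^2gw^{-3}|Du_\delta|$ in \eqref{err} is at most $|Du_\delta|$, and it
tends to $0$ a.e.~by \eqref{zero}. Thus it tends to $0$ in $L^2$. Using
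Fatou's lemma on $\Sigma$, we obtain \eqref{I1} from \eqref{energy}, and then
ii) from \eqref{coerc}. Finally, \eqref{I2} is the limit of the inequality
$\int_\Omega\dv((\Theta R+\tau)\nu_\delta)\leq(\Theta+\tau)P(\Omega)$.
\endproof

We regard $g\NN$ as a function on $\{g>0\}$, computed at each point after
rescaling to $R=1$.

\begin{prop}\label{nullint}
For the function $u$ of Proposition \ref{limit} we have
$\int_{\{g>0\}}g\NN=0$.
\end{prop}

\proof
Let $\zeta=\zeta_1(u)\zeta_2(\xi)\zeta_2(\log f)$, where
$\zeta_1\in C_c^\infty(-\infty,0)$ and $\zeta_2\in C_c^\infty(\R)$ take values
in $[0,1]$ and $|\zeta_2'|\leq1$. Let $\NN_\zeta$ be the function \eqref{N}
associated with $\zeta\phi_1,\zeta\phi_2,\zeta\phi_3$ and $\zeta N\omega$. The
rescaling factor $R$ is constant on each level set. So, by Proposition
\ref{null}, for smooth $u$ the function $g\NN_\zeta$ is the divergence of a
vector field with compact support in $\Omega$. It is also a polynomial of degree
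two in $D^2u$, whose coefficients are continuous functions of $(u,Du)$ with
compact support. By mollification, $\int g\NN_\zeta=0$ for our $u$.

With constants independent of $\zeta$, we have
\[
 |\nabla\zeta|+|\nabla\phi_2|+|\nabla\phi_3|\leq C\G^{1/2},\qquad
 |\phi_1|\leq Cf,\qquad |\nabla\phi_1|\leq Cf\G^{1/2},
\]
and $\phi_2,\phi_3$ are bounded. Together with \eqref{omest}, this gives
\[
 |g\NN_\zeta|\leq Cg(1+|A|^2+\alpha^2+\G)+C|g\,\omega(S)| .
\]
The first term is integrable by Proposition \ref{limit}. The second is
integrable because all the other terms in \eqref{divXi} are. We let
$\zeta\to1$, recalling that $g=0$ a.e.~on $\{u=0\}$, and we conclude by
dominated convergence.
\endproof

\subsection{Proof of Theorem \ref{T3}}
The field $R^{-1}\Xi Y$ is in $W^{1,1}(\Omega)$, and $Du=\mu\nn$ on $\Sigma$
with $\mu\geq0$. Hence
\[
 \int_\Omega\dv(NR^{-1}\Xi Y)=\int_\Sigma N\Xi\,m\,dP .
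\]
We add this identity to \eqref{I1}, \eqref{I2} and the identity of Proposition
\ref{nullint}. Denoting by $\mathcal J$ the sum of the integrands on $\Omega$,
we obtain
\begin{equation}\label{sum}
 \int_\Omega\mathcal J\leq\int_\Sigma\big(\Theta+\tau+m(N\Xi-H_\Sigma)\big)dP .
\end{equation}

At a.e.~point of $\{g=0\}$ we have $\dv Y=0$ and $H=N(1+4c)/R$, by
\eqref{zero}. If $n_0$ is large, at these points
\[
 \mathcal J\geq N(N+1-cN)(1+4c)\geq N(N+2).
\]

At a.e.~point of $\{g>0\}$ the computations leading to \eqref{master} apply,
because they are algebraic identities in $Du$ and $D^2u$. Let $r\leq1$ be the
value of $R$ at the point. After rescaling, the equation
$H=\mathcal F-\eps\dv Y$ reads $\dv Y=U-\eta/(\eps r^2)$. Therefore
\begin{align*}
 \mathcal J-N(N+2)&=I-\eta\dv Y+\frac\tau r(N\lambda+\eta)\\
 &\geq\frac{\eta^2}\eps-C(\eta^2+|\eta|)
 +\Big(\frac{\tau N\lambda}{r}-C_1(1-\gamma)\mathbf 1_{\{|\xi|\leq\xi_0\}}\Big),
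\end{align*}
by Theorem \ref{point}. The last parenthesis is nonnegative: either $\gamma=1$,
or $r\leq r_0$ and \eqref{r0} applies. The constant $C$ does not depend on
$\eps$. So $\mathcal J\geq N(N+2)-C'\eps$ for small $\eps$, with $C'$
independent of $\eps$.

It remains to remove $\rho$ from the boundary term. As $mE_0\leq1$, we have
\[
 m(E_\rho-E_0)\leq(m-m_\rho)E_\rho\lesssim\min\{sf,\ \rho f/s\}\leq\sqrt\rho\,f .
\]
From \eqref{sum} and \eqref{Phi} we deduce that
\[
 \big(N(N+2)-C'\eps\big)|\Omega|\leq\int_\Sigma\Phi(H_\Sigma,\alpha)\,dP
 +\tau P(\Omega)+CN\sqrt\rho\,\sigma(\Sigma)
\]
with $C$ absolute. We let first $\eps\to0$ and then $\tau,\rho\to0$. \qed

\section{The equality case}\label{S5}

We now prove Theorem \ref{T2}, and with it Theorem \ref{T1}. After a dilation
we may assume that $H_0=N$. Then $\Phi(H,\alpha)\leq N+1$, and \eqref{PV}
follows from \eqref{HKI}. Unions of unit Pansu balls give equality, by
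Proposition \ref{char}.

Assume that equality holds in \eqref{PV}. Then $H=N$ on
$\Sigma^*=\Sigma\setminus\Sigma_0$, and equality holds in \eqref{HKI}. Thus
$\Omega$ minimizes the functional $\int_\Sigma\Phi\,dP-N(N+2)|\Omega|$ among
$C^2$ domains with $H\geq N/2$.

\subsection{Minimality equations}

\begin{prop}
The domain $\Omega$ satisfies
\begin{equation}\label{EL}
 \int_{\Sigma^*}\big(q+(2+\alpha^2)|\nabla\vt|^2\big)dP
 =N\int_{\Sigma^*}f\,dP=(N+1)P(\Omega).
\end{equation}
\end{prop}

\proof
Inequality \eqref{HKI} for $\Lambda_r\Omega$ reads
$\int_\Sigma\Phi(N/r,\alpha/r)\,dP\geq rN(N+2)|\Omega|$, with equality at $r=1$.
By \eqref{Phiexp} and dominated convergence we can differentiate at $r=1$. This
gives the second identity in \eqref{EL}.

Let $V$ be a smooth vector field, $F=\langle V,\nn\rangle/|\nn_H|$, and
$\phi\in C_c^1(\Sigma^*)$. On a smooth hypersurface, \eqref{jacobi} gives
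\[
 \int\phi\,\dot H\,dP=\int\Big(\langle\nabla\phi,\nabla F\rangle-q\phi F
 -(H-N)\dv_\Sigma\big(\phi(V-F\nu)\big)\Big)dP .
\]
Both sides are continuous under $C^2$ convergence of hypersurfaces. So the
formula holds on $\Sigma$, where the last term vanishes. For $V=T$ we have
$\dot H=0$ and $F=\alpha$, whence
\begin{equation}\label{J1}
 \int\big(\langle\nabla\phi,\nabla\alpha\rangle-q\phi\alpha\big)dP=0 .
\end{equation}
If $V$ vanishes near $\Sigma_0$, minimality and \eqref{Phiexp} give
\[
 \int\big((N+1)NF-f\dot H-N(N+2)F\big)dP=0,
\]
that is,
\begin{equation}\label{J2}
 \int\big(qfF-\langle\nabla f,\nabla F\rangle\big)dP=N\int F\,dP .
\end{equation}
By density, \eqref{J2} holds for all $F\in C_c^1(\Sigma^*)$.

We take $\phi=\zeta K$ in \eqref{J1} and $F=\zeta f$ in \eqref{J2}, where
$\zeta=\zeta_2(\log f)$ and $\zeta_2$ is as in the proof of Proposition
\ref{nullint}. The gradient $\nabla\vt$ is bounded, because
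$(\cos\vt,\sin\vt)=(|\nn_H|,\nn_T)$. The quantities $A,\alpha,f,K,\nabla\zeta$
are $O(|\nn_H|^{-1})$. So all the integrands are $O(|\nn_H|^{-4})$, and by
\eqref{int3} we can let $\zeta\to1$. We add the two identities and use
$f^2-\alpha K=1$ and \eqref{fid}. This gives the first identity in \eqref{EL}.
\endproof

\subsection{The second fundamental form}
We apply Proposition \ref{null} with $\omega=0$, $\phi_1=\alpha-N\vt$,
$\phi_2=N'\vt$ and $\phi_3=1$. By the approximation and the cutoff used above,
$\int_{\Sigma^*}\NN\,dP=0$. We write $\kappa=1+x$, $a=2+v$ and
$\nabla\vt=Z+\beta$. Since $H=N$, we have $v=-N'x$. Expanding as in
\eqref{expand}, we find
\[
 q+(2+\alpha^2)|\nabla\vt|^2+\NN=2Nf-(N+1)+\QQ_0,
\]
where
\begin{align*}
 \QQ_0={}&(N-1)x^2+v^2-xv+2|b|^2+|A_0|^2+(2+\alpha^2)|\beta|^2\\
 &-\langle vZ+b,\beta\rangle+\big(|b|^2-\tr(JA_0)^2\big)/N'
\end{align*}
is positive definite. By \eqref{EL}, the integral of $\QQ_0$ is zero. Therefore
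on $\Sigma^*$ we have
\begin{equation}\label{model}
 Ae=e\ \text{ for }e\in\HH',\qquad AZ=2Z,\qquad\nabla\vt=Z .
\end{equation}

\subsection{The boundary is a union of Pansu spheres}
Following \cite{CKL1}, we consider the $C^1$ map
\[
 z_0=z-(1+\alpha J)^{-1}\nu:\Sigma^*\to\R^N .
\]
By \eqref{struct} and \eqref{model}, its derivative along $\HH$ vanishes. Then
so does its derivative along the commutator $[e,Je]$ of a $C^1$ unit section
$e$ of $\HH'$. This commutator is transversal to $\HH$, by \eqref{comm}. Hence
$z_0$ is locally constant.

Let $\Sigma_1$ be a connected component of $\Sigma$. By Proposition \ref{char},
the set $\Sigma_1\cap\Sigma^*$ is connected and dense in $\Sigma_1$. After a
left translation we have $z_0=0$ on this set, that is, $\nu=z+\alpha Jz$. It
follows that $|z|=\cos\vt$, and that the outer conormal is
\[
 \langle\nu,dz\rangle+\alpha\big(dt-\langle Jz,dz\rangle\big)
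 =\langle z,dz\rangle+\alpha\,dt .
\]
This form vanishes on $\Sigma_1$, so $\sin\vt\,(dt-\cos^2\vt\,d\vt)=0$. The set
$\{\vt=0\}$ has empty interior, because $Z\vt=1$. After a vertical translation
we obtain
\[
 |z|=\cos\vt,\qquad t=\tfrac12(\vt+\sin\vt\cos\vt).
\]
Thus $\Sigma_1$ is contained in the boundary of the ball \eqref{pansu}. Being a
compact hypersurface without boundary, it is the whole sphere. Since $\alpha$
has the sign of $t$, the set $\Omega$ lies on its inner side. Two Pansu balls
with the same radius cannot be strictly nested, so $\Omega$ is the union of the
balls bounded by the components of $\Sigma$. The proof of Theorems \ref{T1} and
\ref{T2} is complete. \qed

\end{document}
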